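\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{S}^1}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\vep}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Toeplitz matrices with integrable symbols]{Random perturbations of Toeplitz matrices with integrable symbols}
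\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_N(a)$ be the $N\times N$ Toeplitz matrix of an arbitrary integrable symbol $a$. We prove that the empirical eigenvalue distribution of $T_N(a)+\sigma_NE_N$ converges to the distribution of $a$. This holds for the general polynomially small noise that Basak, Paquette and Zeitouni considered for banded matrices. It also holds for any i.i.d.\ noise of finite nonzero variance, provided $e^{-o(\sqrt N)}\le\sigma_N=o(N^{-1/2})$. The scale $\sqrt N$ in the exponent is optimal: if $N^{-1/2}\log(1/\sigma_N)$ is unbounded above, the conclusion fails for a symbol of modulus one. The same construction disproves, for bounded measurable symbols, Widom's conjecture on the eigenvalues of unperturbed Toeplitz matrices.
\end{abstract}

\maketitle

\section{Introduction}

Write $\nu$ for the uniform probability measure on the unit circle $\T\subset\C$. A function $a\in L^1:=L^1(\T,\nu)$ has Fourier coefficients $\hat a(l)=\int a(\zeta)\zeta^{-l}d\nu$, and it is the symbol of the Toeplitz matrices
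\[
T_N(a):=\big(\hat a(i-j)\big)_{i,j=0}^{N-1}.
\]
Let $\mu_a$ be the push-forward of $\nu$ by $a$. For an $N\times N$ matrix $A$, let $s_1(A)\ge\dots\ge s_N(A)$ be its singular values and $\lambda_1(A),\dots,\lambda_N(A)$ its eigenvalues, in order of decreasing modulus. Its empirical spectral distribution is $L_N^A:=N^{-1}\sum_i\delta_{\lambda_i(A)}$. The operator, Hilbert--Schmidt and trace norms are denoted $\|A\|$, $\|A\|_\HS$ and $\|A\|_\tr$.

The eigenvalues of $T_N(a)$ need not follow $\mu_a$: for $a(\zeta)=\zeta$ they are all zero. Basak, Paquette and Zeitouni \cite[Theorem 1.2]{BPZ} showed that, when $a$ is a Laurent polynomial, the eigenvalues of $T_N(a)+N^{-\gamma}E_N$ do follow $\mu_a$, for every $\gamma>1/2$ and every noise of the following kind.

\begin{assumption}\label{ass}
The $N\times N$ random matrices $E_N$ have these two properties.
\begin{enumerate}
\item[(i)] $\E\|E_N\|_\HS^2=O(N^2)$.
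\item[(ii)] To each $\alpha>0$ there corresponds $\beta>0$ such that $\P(s_N(E_N+M_N)\le N^{-\beta})\to0$ whenever the $M_N$ are deterministic and $\|M_N\|=O(N^\alpha)$.
\end{enumerate}
\end{assumption}

General symbols were left open in \cite[Section 1.1]{BPZ}. The result is known for a class of $C^1$ symbols \cite{SV}, and Basak \cite{Basak} has treated continuous symbols. Our main theorem requires nothing of the symbol beyond integrability.

\begin{theorem}\label{thm:main}
Let $a\in L^1$ and $\sigma_N>0$. Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] $E_N$ satisfies Assumption \ref{ass}, and $\sigma_N=N^{-\gamma}$ with $\gamma>1/2$.
\item[(b)] The entries of $E_N$ are independent copies of a fixed nonconstant complex random variable of finite variance, and
\begin{equation}\label{eq:range}
\sqrt N\,\sigma_N\to0,\qquad \frac{\log(1/\sigma_N)}{\sqrt N}\to0 .
\end{equation}
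\end{enumerate}
Then the empirical spectral distribution of $T_N(a)+\sigma_NE_N$ tends to $\mu_a$, weakly in probability.
\end{theorem}

For smooth symbols and Gaussian noise one may take $\sigma_N=e^{-N^\kappa}$ with any $\kappa\in(0,1)$, see \cite{SV}. One might therefore expect Theorem \ref{thm:main} to hold for all subexponentially small noise. This is false, and $\sqrt N$ is the correct scale in \eqref{eq:range}.

\begin{theorem}\label{thm:sharp}
Let $\sigma_N>0$ satisfy $\limsup_N N^{-1/2}\log(1/\sigma_N)=\infty$. There are a measurable symbol $a$ with $|a|=1$ almost everywhere, and integers $N_1<N_2<\cdots$, with the following property. For every $n$ and every matrix $\Delta$ with $\|\Delta\|\le\sigma_{N_n}$, the matrix $T_{N_n}(a)+\Delta$ has at least $10^{-5}N_n$ eigenvalues of modulus at most $1/n$. Moreover, $\min(|\hat a(l)|,|\hat a(-l)|)>1/l$ for infinitely many $l\ge1$.
\end{theorem}

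Assumption \ref{ass}(i) gives $\P(\|E_N\|>N^2)\to0$. Apply Theorem \ref{thm:sharp} to the sequence $N^2\sigma_N$. Since $\mu_a$ is carried by $\T$, the conclusion of Theorem \ref{thm:main} fails for the resulting symbol and \emph{every} noise satisfying (i).

The case $\Delta=0$ is also of interest. Widom \cite{Widom} conjectured that $L_N^{T_N(a)}\to\mu_a$ unless $a$ extends analytically to an annulus $r<|\zeta|<1$ or $1<|\zeta|<R$; see also \cite[Section 1]{Libby} for this formulation. Such an extension, with boundary values taken in $L^1$ or as distributions, forces $\hat a(-l)$ or $\hat a(l)$ to decay exponentially. Theorem \ref{thm:sharp} therefore has the following consequence.

\begin{corollary}\label{cor:widom}
There is a symbol $a\in L^\infty$ that extends analytically to no annulus $r<|\zeta|<1$ or $1<|\zeta|<R$, and for which $L_N^{T_N(a)}$ does not converge to $\mu_a$.
\end{corollary}

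\begin{remark}
In \cite[Remark 1.4]{BPZ} it was suggested that the noise need not decay polynomially, and that $\sqrt N\sigma_N\to0$ should suffice. Theorem \ref{thm:main}(b) confirms that arbitrarily slow decay is allowed for i.i.d.\ noise. Under Assumption \ref{ass} alone it is not. Let $a(\zeta)=\zeta$, take integers $n\to\infty$ with $n=o(\log N)$, and let $R$ consist of every $n$th nonzero entry of $T_N(a)$. Put $\sigma_N=(nN)^{-1/2}$ and $E_N=-R/\sigma_N+N^{-2}G_N$, where $G_N$ has i.i.d.\ standard Gaussian entries. Assumption \ref{ass} holds. However $(T_N(a)-R)^n=0$, so $\|(T_N(a)+\sigma_NE_N)^n\|\le2^n/N$ with probability $1-o(1)$, and all eigenvalues tend to zero.
\end{remark}

Theorem \ref{thm:main} rests on a deterministic statement. Define the logarithmic potential of a measure, and the truncated log-determinant of a matrix, by
\[
\cL_\mu(z):=\int\log|w-z|\,d\mu(w),\qquad
\Phi_\vep(A):=\sum_i\log\max(s_i(A),\vep)\quad(0<\vep\le1).
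\]

\begin{theorem}\label{thm:det}
Let $a\in L^1$. If $\vep_N\to0$ and $\log(1/\vep_N)=o(\sqrt N)$, then for every disc $B\subset\C$,
\[
\int_B\Big|\frac1N\Phi_{\vep_N}(T_N(a)-z)-\cL_{\mu_a}(z)\Big|\,d^2z\to0 .
\]
\end{theorem}

\subsection{Related results and open questions}
Regularization of the spectrum by polynomially small noise was studied in \cite{GWZ}, and for triangular banded matrices in \cite{BPZ0}. Sj\"ostrand and Vogel \cite{SV} allow infinitely many diagonals, under a summability condition of the type $\sum|l\,\hat a(l)|<\infty$, with complex Gaussian noise. For those symbols they reach smaller $\sigma_N$ than \eqref{eq:range} permits, and obtain almost sure convergence. O'Rourke and Wood \cite{OW} treat slowly growing bandwidth. No\"el \cite{Noel} treats twisted Toeplitz matrices whose symbols are rough in the position variable but smooth on the circle. The survey \cite{Basak}, with its result for continuous symbols and polynomially small noise, is the closest earlier work that we know.

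Truncated products of singular values serve as deterministic equivalents of noisy determinants in \cite{BPZ0,VZ}, and Section \ref{sec:noise} follows that idea. For a fixed truncation level, the limit of $N^{-1}\Phi_\vep$ is given by the Avram--Parter theorem (see \cite{BS}) and its extension to $L^1$. The point of Theorem \ref{thm:det} is that $\vep_N$ may decrease at a rate unrelated to the regularity of $a$. Localization on the circle is a classical tool for Toeplitz operators and determinants \cite{Basor,BS}. Our version uses the rotation trick familiar from $K$-theory. It was suggested by the fact, exploited in numerical linear algebra, that a Toeplitz matrix couples separated frequency ranges with low numerical rank \cite{BKW}.

Theorems \ref{thm:main} and \ref{thm:sharp} do not decide the borderline case in which $\log(1/\sigma_N)$ is exactly of order $\sqrt N$. The failure in Corollary \ref{cor:widom} is along a subsequence, and we make no claim about Widom's conjecture for continuous symbols.

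\subsection*{Outline of the paper}
Section \ref{sec:outline} explains the two main arguments. In Section \ref{sec:noise} we deduce Theorem \ref{thm:main} from Theorem \ref{thm:det}, which is proved in Section \ref{sec:det}. Section \ref{sec:sharp} contains the construction behind Theorem \ref{thm:sharp}. Standard matrix inequalities are gathered in Appendix \ref{app}.

\section{Outlines of the proofs of Theorems \ref{thm:det} and \ref{thm:sharp}}\label{sec:outline}

In Theorem \ref{thm:det} only the lower bound on $\Phi_{\vep_N}$ is difficult. Call the limiting shortfall, integrated over $B$, the \emph{defect} of $a$. If $a$ is close to a constant $c$, then most eigenvalues of $T_N(a)$ are close to $c$, however non-normal the matrix is. This bounds the defect by a multiple of $\|a-c\|_1$.

Suppose next that $a$ agrees with $a_1$ and $a_2$ on two open sets covering the circle, and put $b=a_1+a_2-a$. At each point, $\diag(a,b)$ is $\diag(a_1,a_2)$ with its entries possibly exchanged. A unitary matrix trigonometric polynomial of degree $O(n)$ performs this exchange with error $e^{-n}$. On Toeplitz matrices it acts by unitary conjugation, up to an error of rank $O(n)$. We need $n\approx\log(N/\vep_N)$, and each unit of rank changes $\Phi_{\vep_N}$ by $O(\log(N/\vep_N))$. The total cost is $O(\log^2(N/\vep_N))=o(N)$, so the defect is subadditive under gluing. Approximation of $a$ by step functions then shows that it vanishes.

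For Theorem \ref{thm:sharp} we create many Jordan chains at the eigenvalue $0$. Let $u=1/a$ be meromorphic in the disc, with $K$ zeros and few poles. The semi-infinite Toeplitz operator then has about $K$ infinite Jordan chains. Their first $\ell$ vectors survive truncation to size $N$ if about $2K\ell$ integrals vanish; these are Fourier coefficients, of index near $N$, involving $u,u^2,\dots,u^\ell$. We insert $K\asymp\sqrt N$ zeros close to the circle in such a way that these integrals are exponentially small in $\sqrt N$, for $\ell\asymp\sqrt N$. A small rapid oscillation of $u$ makes the equations quantitatively independent, so that a tiny correction solves them exactly. The product $K\ell$ is a fixed fraction of $N$, even though the symbol moves arbitrarily little in the weak-$*$ topology. Baire's theorem then gives one symbol that works for infinitely many $N$.

\section{Proof of Theorem \ref{thm:main} using Theorem \ref{thm:det}}\label{sec:noise}

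For i.i.d.\ noise as in (b) we use two results of Tao and Vu. First, Assumption \ref{ass} holds \cite[Theorem 2.1]{TV08}. Second, there are $c,\theta\in(0,1)$ such that, for any deterministic matrices $M_N$, with probability $1-o(1)$,
\begin{equation}\label{eq:TV}
s_{N-i}(M_N+N^{-1/2}E_N)\ge ci/N\qquad\text{for all }N^\theta\le i<N;
\end{equation}
see \cite{TV10} and \cite[Lemma 4.11]{BC}. The first result does not apply to superpolynomially small noise. The following lemma takes its place. Its proof combines row-by-row exposure, which goes back to Koml\'os, with the usual net argument for nearly sparse vectors.

\begin{lemma}\label{lem:rows}
Let $E_N=(e_{ij})$ be as in Theorem \ref{thm:main}(b). Let $e^{-\sqrt N}\le\sigma\le1/N$, and let $X=M_N+\sigma E_N$ with $M_N$ deterministic and $\|M_N\|=O(N)$. Put $n_0=\lfloor N^{1/10}\rfloor$, and let $X'$ consist of the first $N-n_0$ rows of $X$. With probability $1-o(1)$, we have $s_{N-n_0}(X')\ge\sigma^3$, and each of the last $n_0$ rows of $X$ is at distance at least $\sigma^8$ from the span of the rows preceding it.
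\end{lemma}

\begin{proof}
Since $e_{11}$ is nonconstant, there is $c\in(0,1)$ with $\P(|e_{11}-w|\le c)\le1-c$ for all $w\in\C$. Let $R_i$ be the rows of $X$ and put $t=c\sigma/\sqrt N$. If $x$ is a fixed unit vector whose largest coordinate is $x_j$, then
\begin{equation}\label{eq:onestep}
\P\big(|R_ix|\le t\ \big|\ \text{all entries other than }e_{ij}\big)\le1-c .
\end{equation}
Also, $|R_ix|$ is a lower bound for the distance from $R_i$ to the span of any rows that annihilate $x$.

Fix $i\le N-n_0$ and condition on the other rows of $X'$. In their common kernel choose unit vectors $x^1,\dots,x^{n_0}$ successively, so that $x^l$ vanishes at the positions $j_1,\dots,j_{l-1}$, where $j_l$ is the position of a largest coordinate of $x^l$. Reveal the entries of $R_i$, ending with the positions $j_{n_0},\dots,j_1$ in this order. By \eqref{eq:onestep}, $R_i$ lies within distance $t$ of the span of the other rows of $X'$ with probability at most $(1-c)^{n_0}$. A union bound gives $s_{N-n_0}(X')\ge t/\sqrt N\ge\sigma^3$ with probability $1-o(1)$.

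Put $n_1=\lfloor N^{2/5}\rfloor$. The unit vectors with at most $n_1$ nonzero coordinates have a $\sigma^5$-net of size at most $N^{n_1}(3\sigma^{-5})^{2n_1}=e^{O(N^{9/10})}$. For each $y$ in the net, $\P(\|X'y\|\le t)\le(1-c)^{N-n_0}$. So, with probability $1-o(1)$, we have $\|X'y\|>t$ throughout the net and $\|X'\|\le N^2$. On this event every unit vector $x\in\ker X'$ has more than $n_1$ coordinates of modulus at least $\sigma^6$. Otherwise $x$ would be within $2\sigma^5$ of a net point $y$, and $\|X'y\|\le2N^2\sigma^5<t$.

For $i>N-n_0$, condition on $R_1,\dots,R_{i-1}$, assume the preceding event, and choose a unit vector $x$ in the common kernel of these rows. For a real random variable $Y$ put $q(Y)=\sup_w\P(|Y-w|\le c\sigma^7/2)$. If $|x_j|\ge\sigma^6$, then the real or the imaginary part of $\sigma e_{ij}x_j$ has $q\le1-c/2$, and the same choice works for at least $n_1/2$ indices. The Kolmogorov--Rogozin inequality \cite{Rog} states that $q(\sum Y_j)\le C(\sum(1-q(Y_j)))^{-1/2}$ for independent $Y_j$, with $C$ absolute. Hence $|R_ix|\le\sigma^8$ has conditional probability $O(n_1^{-1/2})$. Since $n_0n_1^{-1/2}\to0$, a union bound finishes the proof.
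\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to show that every subsequence has a further subsequence along which the conclusion holds. The notations $O_\P$ and $o_\P$ refer to bounds in probability. Put $\delta=\sqrt N\sigma_N$ and $\vep=\sqrt\delta$. In both cases $\delta\to0$, $\log(1/\delta)=o(\sqrt N)$, and
\begin{equation}\label{eq:noisetr}
\|\sigma_NE_N\|_\tr\le\delta\|E_N\|_\HS=O_\P(N\delta).
\end{equation}
By Theorem \ref{thm:det} we may assume that, for almost every $z$, both $N^{-1}\Phi_\vep(T_N(a)-z)$ and $N^{-1}\Phi_{\sqrt\vep}(T_N(a)-z)$ converge to the finite number $\cL_{\mu_a}(z)$. We may also assume that $\sigma_N\ge1/N$ for all $N$, or that $\sigma_N<1/N$ for all $N$.

Fix such a $z$ and put $X=T_N(a)+\sigma_NE_N-z$. By \eqref{eq:noisetr} and \eqref{eq:lip}, $N^{-1}\Phi_\vep(X)$ and $N^{-1}\Phi_{\sqrt\vep}(X)$ tend to $\cL_{\mu_a}(z)$ in probability. Let $r$ be the number of singular values of $X$ below $\vep$. Each of them contributes $\frac14\log(1/\delta)$ to $\Phi_{\sqrt\vep}(X)-\Phi_\vep(X)$, and the other contributions are nonnegative. Therefore
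\begin{equation}\label{eq:r}
r\log(1/\delta)=o_\P(N).
\end{equation}
We claim that the nonnegative quantity
\[
\Xi:=\Phi_\vep(X)-\log|\det X|=\sum_{0\le i<r}\log\frac{\vep}{s_{N-i}(X)}
\]
is $o_\P(N)$. The bounds below hold with probability $1-o(1)$. We use that $\|T_N(a)\|=O(N)$, by \eqref{eq:toeptr}.

In case (a), Assumption \ref{ass}(ii) gives $s_N(X)\ge N^{-C}$. Thus $\Xi\le Cr\log N$, and \eqref{eq:r} applies.

In case (b) with $\sigma_N\ge1/N$, we again have $s_N(X)\ge N^{-C}$. In addition \eqref{eq:TV} gives $s_{N-i}(X)\ge c\delta i/N$ for $i\ge N^\theta$. Since $r=o_\P(N)$,
\[
\Xi\le O(N^\theta\log N)+r\log\frac1{c\delta}+r\log\frac{eN}r=o_\P(N).
\]

In case (b) with $\sigma_N<1/N$ we use Lemma \ref{lem:rows}. The number $|\det X|$ is the product of the singular values of $X'$ and the $n_0$ distances in that lemma. By interlacing, $s_i(X')\ge s_{i+n_0}(X)$. For the at most $r$ indices with $s_{i+n_0}(X)<\vep$ we use $s_i(X')\ge\sigma_N^3$ instead. As $\|X\|\le N^2$,
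\[
\Xi\le2n_0\log N+(3r+8n_0)\log(1/\sigma_N)=o_\P(N),
\]
where we used $\log(1/\sigma_N)\le2\log(1/\delta)$. This proves the claim.

Let $\mu_N$ be the empirical spectral distribution of $T_N(a)+\sigma_NE_N$. We have shown that $f_N(z):=\cL_{\mu_N}(z)-\cL_{\mu_a}(z)\to0$ in probability for almost every $z$. Hence $\int_B\min(1,|f_N|)\to0$ in probability for every disc $B$. By \eqref{eq:weyl}, \eqref{eq:toeptr} and \eqref{eq:noisetr}, $\int|w|\,d\mu_N=O_\P(1)$. Since $\|\log|\cdot-w|\|_{L^2(B)}\le C_B(1+|w|)$, it follows that $\|f_N\|_{L^2(B)}=O_\P(1)$. By Cauchy--Schwarz, $f_N\to0$ in $L^1(B)$ in probability. For $\varphi\in C_c^\infty(\C)$ we obtain
\[
\int\varphi\,d(\mu_N-\mu_a)=\frac1{2\pi}\int f_N\,\nabla^2\varphi\;d^2z\to0
\]
in probability. As $\mu_a$ is a probability measure, this gives weak convergence.
\end{proof}

\section{Proof of Theorem \ref{thm:det}}\label{sec:det}

Fix the disc $B$ and the sequence $\vep_N\le1$. For $a\in L^1$ define
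\[
\cD_N(a,z):=\cL_{\mu_a}(z)-\frac1N\Phi_{\vep_N}(T_N(a)-z),\qquad
\cD(a):=\limsup_{N\to\infty}\int_B\cD_N(a,z)\,d^2z .
\]
We need three properties of the defect $\cD$.

\begin{lemma}\label{lem:upper}
The negative part of $\cD_N(a,\cdot)$ tends to $0$ in $L^1(B)$.
\end{lemma}

\begin{lemma}\label{lem:const}
There is a constant $C_B$ such that $\cD(a)\le C_B\|a-c\|_1$ for all $a\in L^1$ and $c\in\C$.
\end{lemma}

\begin{lemma}[Gluing]\label{lem:glue}
Let $O_1,O_2$ be open sets covering $\T$. If $a,a_1,a_2\in L^1$ and $a=a_i$ on $O_i$ for $i=1,2$, then $\cD(a)\le\cD(a_1)+\cD(a_2)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:det}]
By Lemma \ref{lem:upper} it suffices to prove $\cD(a)\le0$. Let $\eta>0$. Choose a partition of $\T$ into arcs $I_1,\dots,I_n$, and constants $c_j$, with $\sum_j\int_{I_j}|a-c_j|\,d\nu<\eta$. Then choose an open neighborhood $G$ of the set of endpoints so small that $\sum_j\int_G|a-c_j|\,d\nu<\eta$. Put
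\[
a_j=\begin{cases}a&\text{on }I_j\cup G,\\ c_j&\text{elsewhere,}\end{cases}
\qquad
g_j=\begin{cases}a&\text{on }I_1\cup\dots\cup I_j\cup G,\\ c_1&\text{elsewhere.}\end{cases}
\]
Then $g_1=a_1$ and $g_n=a$. For $j\ge2$, the function $g_j$ equals $a_j$ on the open set $I_j\cup G$, and equals $g_{j-1}$ on the open set $(\T\setminus I_j)\cup G$. Lemmas \ref{lem:glue} and \ref{lem:const} give
\[
\cD(a)\le\sum_j\cD(a_j)\le C_B\sum_j\|a_j-c_j\|_1\le2C_B\eta .\qedhere
\]
\end{proof}

\subsection{Two direct bounds on the defect}
Let $C_N$ be the cyclic shift, with entries $1$ where $i-j\equiv1\pmod N$ and $0$ elsewhere. It is unitary, and its eigenvalues are the $N$th roots of unity.

\begin{proof}[Proof of Lemma \ref{lem:upper}]
For fixed $\vep$ and $f\in L^1$,
\[
N^{-1}\Phi_\vep(T_N(f))\to\int\log\max(|f|,\vep)\,d\nu .
\]
For a Laurent polynomial this follows from \eqref{eq:rank}, since $T_N(f)-f(C_N)$ has bounded rank. It extends to $L^1$ because both sides are $\vep^{-1}$-Lipschitz in $f$, by \eqref{eq:lip} and \eqref{eq:toeptr}. As $\Phi_\vep$ increases with $\vep$, letting $\vep\downarrow0$ gives $\liminf_N\cD_N(a,z)\ge0$ wherever $\cL_{\mu_a}(z)$ is finite. Finally $\Phi_{\vep_N}(A)\le\|A\|_\tr$, so the negative part of $\cD_N(a,z)$ is at most $|\cL_{\mu_a}(z)|+\|a\|_1+|z|$. Dominated convergence applies.
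\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:const}]
The function $\psi(w)=\int_B\log|w-z|\,d^2z$ is Lipschitz on $\C$, say with constant $C$. Let $\lambda_i$ be the eigenvalues of $T_N(a)$. Since $\Phi_\vep\ge\log|\det|$,
\[
\int_B\cD_N(a,z)\,d^2z\le\int\psi(a)\,d\nu-\frac1N\sum_i\psi(\lambda_i)
\le C\|a-c\|_1+\frac CN\sum_i|\lambda_i-c| .
\]
By \eqref{eq:weyl} and \eqref{eq:toeptr}, $\sum_i|\lambda_i-c|\le\|T_N(a-c)\|_\tr\le N\|a-c\|_1$.
\end{proof}

\subsection{Exchanging two symbols}

\begin{proof}[Proof of Lemma \ref{lem:glue}]
Put $b=a_1+a_2-a$, and consider the disjoint compact sets $K_1=\T\setminus O_2$ and $K_2=\T\setminus O_1$. We have $(a,b)=(a_1,a_2)$ on $K_1$ and $(a,b)=(a_2,a_1)$ on $K_2$. Elsewhere all four functions agree. In particular,
\begin{equation}\label{eq:potsum}
\cL_{\mu_a}+\cL_{\mu_b}=\cL_{\mu_{a_1}}+\cL_{\mu_{a_2}} .
\end{equation}

Fix a trigonometric polynomial $q$ with $0\le q\le1$ on $\T$, $q\le1/4$ on $K_1$, and $q\ge3/4$ on $K_2$. Put
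\[
n=\lceil16\log(N/\vep_N)\rceil,\qquad D=n\deg q,\qquad
p=\sum_{j>n/2}\binom njq^j(1-q)^{n-j}.
\]
Then $0\le p\le1$. Hoeffding's inequality gives $p\le e^{-n/8}$ on $K_1$ and $1-p\le e^{-n/8}$ on $K_2$. By the Fej\'er--Riesz theorem there are polynomials $f,g$ of degree at most $D$ with $|f|^2=1-p$ and $|g|^2=p$ on $\T$. The matrix
\[
U=\begin{pmatrix}f&g\\-\bar g&\bar f\end{pmatrix}
\]
is unitary at every point of $\T$, and
\[
S:=U\diag(a_1,a_2)U^*=
\begin{pmatrix}(1-p)a_1+pa_2&fg\,(a_2-a_1)\\ \bar f\bar g\,(a_2-a_1)&pa_1+(1-p)a_2\end{pmatrix}.
\]
Each entry of $S-\diag(a,b)$ is bounded pointwise by $e^{-n/16}|a_1-a_2|$. Let $T_N(S)$ be the $2N\times2N$ matrix with blocks $T_N(S_{ij})$. By \eqref{eq:toeptr},
\begin{equation}\label{eq:glue1}
\|T_N(S)-T_N(a)\oplus T_N(b)\|_\tr\le4\vep_N\|a_1-a_2\|_1 .
\end{equation}

Regard the entries of $U$ as Laurent polynomials and put $W=U(C_N)$. This is a unitary $2N\times2N$ matrix. If $f_1,f_2$ are Laurent polynomials with exponents in $[-D,D]$ and $x\in L^1$, then $f_1(C_N)T_N(x)f_2(C_N)$ and $T_N(f_1xf_2)$ have the same $(i,j)$ entry whenever $D\le i,j<N-D$, because no index wraps around. Consequently
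\begin{equation}\label{eq:glue2}
\rank\Big(W\big(T_N(a_1)\oplus T_N(a_2)\big)W^*-T_N(S)\Big)\le8D .
\end{equation}
Both matrices in \eqref{eq:glue2} have norm $O(N)$. The function $\Phi_\vep$ is unitarily invariant and additive over direct sums. Combining \eqref{eq:potsum}--\eqref{eq:glue2} with \eqref{eq:lip} and \eqref{eq:rank}, we find that
\[
\cD_N(a,z)+\cD_N(b,z)-\cD_N(a_1,z)-\cD_N(a_2,z)=O\Big(\frac{\log^2(N/\vep_N)}N\Big)=o(1),
\]
uniformly for almost every $z\in B$. Integrate over $B$ and apply Lemma \ref{lem:upper} to $b$.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

Put $c_0=10^{-5}$, and let $P(w,v)=(1-|w|^2)/|v-w|^2$ be the Poisson kernel. Let $\cA$ be the set of continuous $a:\T\to\C$ such that $\|a\|_\infty<1$ and
\[
h_a(v):=\int P(a(\zeta),v)\,d\nu(\zeta)>\frac12\qquad\text{for all }v\in\T .
\]
This set contains $0$ and is open in the uniform norm. The main work is in the following density statement.

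\begin{proposition}\label{prop:dense}
Let $a\in\cA$, $\vep>0$ and $l_0\ge1$. There is $J$ such that, for every sufficiently large $N$, one can find $b\in\cA$ and an integer $1\le\ell\le J\sqrt N$ with
\[
|b|\ge1-\vep,\qquad \max_{|l|\le l_0}|\hat b(l)-\hat a(l)|<\vep,\qquad \dim\ker T_N(b)^\ell\ge4c_0N .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $\mathcal X$ be the weak-$*$ closure of $\cA$ in the unit ball of $L^\infty$. It is compact and metrizable, and its topology is that of convergence of each Fourier coefficient. For $n\ge1$ consider three conditions on $a\in\mathcal X$:
\begin{enumerate}
\item $\|a\|_2>1-1/n$;
\item $\min(|\hat a(l)|,|\hat a(-l)|)>1/l$ for some $l\ge n$;
\item for some $N\ge n$ and $\ell\ge1$ with $\sigma_N\le e^{-n\ell}$, at least $4c_0N$ singular values of $T_N(a)^\ell$ are strictly less than $e^{-n\ell}$.
\end{enumerate}
Each defines an open subset of $\mathcal X$. The first and third sets are dense, by Proposition \ref{prop:dense} and the hypothesis on $\sigma_N$. For the second, let $a\in\cA$ and fix a small $t>0$. The functions $a+t(\zeta^l+\zeta^{-l})$ lie in $\cA$, satisfy (2) for large $l$, and tend to $a$ in $\mathcal X$. By Baire's theorem, some $a\in\mathcal X$ satisfies all three conditions for all $n$. Since $\|a\|_\infty\le1=\|a\|_2$, we have $|a|=1$ almost everywhere.

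Take $N,\ell$ as in (3), and let $X=T_N(a)+\Delta$ with $\|\Delta\|\le\sigma_N$. As $\|T_N(a)\|\le1$,
\[
\|X^\ell-T_N(a)^\ell\|\le(1+\sigma_N)^\ell-1\le(2^\ell-1)e^{-n\ell}.
\]
So all singular values of $X^\ell$ are at most $2^\ell$, and at least $4c_0N$ of them are at most $2^\ell e^{-n\ell}$. Apply \eqref{eq:weyl} to $X^\ell$ with $j=N-\lfloor c_0N\rfloor$. This gives $|\lambda_j(X)|^{\ell j}\le2^{\ell j}e^{-3c_0Nn\ell}$. Thus at least $c_0N$ eigenvalues of $X$ have modulus at most $2e^{-3c_0n}$. Passing to a subsequence of the values of $n$ completes the proof.
\end{proof}

\subsection{A criterion for long Jordan chains}
For symbols of nonzero winding number, $\det T_N$ is known to be governed by Fourier coefficients of index near $N$ of an auxiliary function; see \cite{BW}. The next lemma is a statement of the same kind for Jordan chains. Contour integrals are over $\T$.

\begin{lemma}\label{lem:chains}
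Let $0\le d<K\le N$ and $u=\zeta^{-d}Qw$. Here $Q$ is a polynomial of degree $K$ with all zeros in $0<|\zeta|<1$, and $w$ is holomorphic and zero-free near the closed unit disc. Suppose that
\begin{equation}\label{eq:moments}
\oint\zeta^{-N}u^m\,\frac p{Q^2}\,d\zeta=0
\end{equation}
for $1\le m\le\ell$ and all polynomials $p$ of degree at most $2K-2$. Then
\[
\dim\ker T_N(1/u)^\ell\ge(K-d)\ell .
\]
\end{lemma}

\begin{proof}
Identify $\C^N$ with the polynomials of degree less than $N$, and let $\Pi$ be the orthogonal projection of $L^2(\T)$ onto them. Then $T:=T_N(1/u)$ is the map $f\mapsto\Pi(f/u)$.

Consider the functions
\[
f=\sum_{m=1}^\ell u^m\frac{p_m}Q,\qquad\deg p_m<K .
\]
They are holomorphic near the closed disc, except for a pole of order at most $d\ell$ at $0$. We have
\begin{equation}\label{eq:shift}
\frac fu=\frac{p_1}Q+Sf,\qquad Sf:=\sum_{m=2}^\ell u^{m-1}\frac{p_m}Q .
\end{equation}
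If $f=0$, then $p_1/Q$ has no poles at the zeros of $Q$, so $p_1=0$; repeating the argument gives $p_m=0$ for all $m$. Hence these functions form a space of dimension $K\ell$, on which $S$ is well defined and $S^\ell=0$. The subspace $V$ of those that are holomorphic at $0$ has dimension at least $(K-d)\ell$. It is invariant under $S$, by \eqref{eq:shift}.

Let $f\in V$ and write $f=\Pi f+\zeta^Ng$, with $g$ holomorphic near the closed disc. For $\deg p<K$, the function $\zeta^{-N}(\Pi f)p/Q$ is holomorphic in $|\zeta|\ge1$ and $O(\zeta^{-2})$ at infinity, so its integral vanishes. Together with \eqref{eq:moments} this gives $\oint gp/Q\,d\zeta=0$. Write $g=Qg_1+q$ with $g_1$ holomorphic and $\deg q<K$. If $q\ne0$, the choice $p=\zeta^{K-1-\deg q}$ makes the integral nonzero. So $q=0$, and $\zeta^Ng/u$ has only Fourier modes of index at least $N$. Since $p_1/Q$ has only negative modes,
\[
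T\,\Pi f=\Pi(f/u)=\Pi Sf .
\]
Therefore $\Pi V\subset\ker T^\ell$.

It remains to see that $\Pi$ is injective on $V$. By the last identity its kernel is $S$-invariant. If it were nonzero, it would contain some $f\ne0$ with $Sf=0$, that is, $f=\zeta^{-d}wp_1$. Such an $f$ vanishes at $0$ to order less than $K\le N$, which contradicts $\Pi f=0$.
\end{proof}

\subsection{An approximate solution}
Fix $a,\vep,l_0$ as in Proposition \ref{prop:dense}. We first choose a large integer $J$, then a Laurent polynomial $u_0$, and finally let $N\to\infty$. Inequalities are asserted for sufficiently large $J$ and then sufficiently large $N$. We shall use the elementary fact that
\begin{equation}\label{eq:avg}
\int f(\zeta,\zeta^n)\,d\nu(\zeta)\to\iint f(\zeta,\xi)\,d\nu(\zeta)\,d\nu(\xi)\qquad(n\to\infty),
\end{equation}
uniformly for $f$ in a compact subset of $C(\T\times\T)$.

\smallskip
\emph{Choice of $J$.} Put
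\[
\tau=\frac{1000}J,\qquad\eta=\sqrt\tau,\qquad\rho=1-\eta,\qquad
\beta(\xi)=\frac{\rho-e^{-\tau}\xi}{1-\rho e^{-\tau}\xi}.
\]
This is a Blaschke factor for the disc $|\xi|\le e^\tau$, so $|\beta|\le1$ there. Its zero $\rho e^\tau$ lies in $(0,1)$. On $\T$,
\[
1-|\beta(\xi)|^2=\frac{(1-\rho^2)(1-e^{-2\tau})}{|1-\rho e^{-\tau}\xi|^2}\le\frac{4\eta\tau}{|1-\rho e^{-\tau}\xi|^2}.
\]
Hence $|\beta|\ge1-4\eta$ on $\T$. The same formula and a differentiation give
\begin{equation}\label{eq:beta}
|\beta(\xi)|\ge1-4\eta\tau\quad(\xi\in\T,\ \Re\xi\le0),\qquad
|\beta'(\xi)|\le8\eta\quad(\Re\xi\le\tfrac12).
\end{equation}
Also $\|\beta-1\|_2^2\le2-2\beta(0)=2\eta$. Define
\[
Z(\xi)=\frac{1-6\eta}{\beta(\xi)\exp(\ii\tau\xi^J)} .
\]
For large $J$ we then have $8\eta<\vep$ and
\begin{equation}\label{eq:Z}
1-7\eta\le|Z|\le1-\tfrac32\eta\ \text{ on }\T,\qquad\|Z-1\|_2<\vep/4 .
\end{equation}

\smallskip
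\emph{Choice of $u_0$.} There is a Laurent polynomial $u_0$, with a pole at $0$, such that
\begin{enumerate}
\item[(U1)] $\big||u_0|-1\big|\le\eta\tau$ on $\T$;
\item[(U2)] $\nu\{|u_0-v|<\tau/10\}\ge\tau/100$ for every $v\in\T$;
\item[(U3)] the Fourier coefficients of $1/u_0-a$ of index $|l|\le l_0$ have modulus less than $\vep/4$;
\item[(U4)] $\min_{v\in\T}\iint P(Z(\xi)/u_0(\zeta),v)\,d\nu(\zeta)\,d\nu(\xi)>1/2$.
\end{enumerate}
To see this, consider the continuous unimodular functions $b_n=(a+\zeta^n)/(1+\bar a\zeta^n)$. For $|w|<1$, the map $\xi\mapsto(w+\xi)/(1+\bar w\xi)$ sends $\nu$ to $P(w,\cdot)\,d\nu$, whose mean is $w$. By \eqref{eq:avg}, $b_n\to a$ in the weak-$*$ sense and $\mu_{b_n}\to h_a\,d\nu$ weakly. The limit has no atoms, so the latter convergence is uniform over arcs. An arc of half-angle $\tau/11$ has limiting mass greater than $\tau/(22\pi)>\tau/100$. Moreover, uniformly in $v$,
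\[
\iint P(Z(\xi)b_n(\zeta),v)\,d\nu\,d\nu\to\iint P(Z(\xi)\lambda,v)\,h_a(\lambda)\,d\nu(\lambda)\,d\nu(\xi)\ge\min h_a>\tfrac12 .
\]
So we may take $n$ large, and let $u_0$ be a sufficiently good uniform approximation to $1/b_n$. If necessary, add a small multiple of $\zeta^{-1}$ to create the pole. Let $d$ be its order.

\smallskip
\emph{The function $u$.} Let $k$ be the largest integer with $20000\,(Jk)^2\le N$, and put
\[
M=Jk,\qquad\ell=JM,\qquad H=\tau\ell=1000M .
\]
Thus $N\ge20HM$ and $M^2\sim N/20000$. Define
\[
u(\zeta)=g(\zeta)\exp(\ii\tau\zeta^M),\qquad g(\zeta)=u_0(\zeta)\beta(\zeta^k).
\]
Let $Q_0$ be the monic polynomial whose zeros are those of $u_0$ in $0<|\zeta|<1$, with multiplicity. Then $u$ has the form required in Lemma \ref{lem:chains}, with
\[
Q=Q_0\cdot(\zeta^k-\rho e^\tau),\qquad K=k+\deg Q_0\le3k/2 .
\]
On the annulus $1\le|\zeta|\le e^{1/M}$, both $|Q|$ and $1/|Q|$ are bounded independently of $N$. There we also have $|\zeta^k|\le e^\tau$, and hence $|u|\le(1+2\eta\tau)e^{e\tau}\le e^{3\tau}$.

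Let $\cF$ be the space of polynomials
\[
F(\zeta,v)=\sum_{m=1}^\ell p_m(\zeta)v^m,\qquad\deg p_m\le2K-2,
\]
with the Euclidean norm $\|F\|$ of the coefficients. Put $G_F(\zeta)=F(\zeta,u(\zeta))$. On the annulus $|\zeta|^{2K}\le e$, so Cauchy--Schwarz gives
\begin{equation}\label{eq:growth}
|G_F|\le\sum_m|p_m||u|^m\le e\sqrt{2K\ell}\,e^{3H}\|F\|\le e^{4H}\|F\| .
\end{equation}
Move contours to $|\zeta|=e^{1/M}$, where $|\zeta|^{-N}\le e^{-20H}$. This yields
\begin{equation}\label{eq:small}
\Big|\int\zeta^{1-N}\frac{G_F}{Q^2}\,d\nu\Big|\le e^{-15H}\|F\|,\qquad
\Big(\sum_{l\ge N}|\widehat{G_F}(l)|^2\Big)^{1/2}\le e^{-15H}\|F\| .
\end{equation}
The first bound says that $u$ nearly satisfies \eqref{eq:moments}.

\subsection{Lower bound on the restriction to the graph}
The factor $\exp(\ii\tau\zeta^M)$ makes $u$ take each unimodular value many times. This allows $F$ to be recovered from $G_F$.

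\begin{lemma}\label{lem:norming}
For every $F\in\cF$ we have $\|G_F\|_2\ge e^{-M}\|F\|$.
\end{lemma}

\begin{proof}
Fix $v\in\T$; all estimates will be uniform in $v$. Call an $M$th root of unity $\omega$ \emph{good} if $\Re\,\omega^k\le0$ and $|g(\omega)e^{\ii\tau/2}-v|<\tau/8$.

We first count the good roots. At least $J/3$ of the $J$th roots of unity $\xi$ have $\Re\xi\le0$. Fix one and put $v'=ve^{-\ii\tau/2}|\beta(\xi)|/\beta(\xi)$. The arcs of measure $1/k$ centered at the solutions of $\omega^k=\xi$ cover $\T$. By (U2), at least $\tau k/100$ of them meet $\{|u_0-v'|<\tau/10\}$. Their centers satisfy $|u_0(\omega)-v'|<\tau/9$, by uniform continuity of $u_0$. By \eqref{eq:beta} these centers are good, since $\tau/9+4\eta\tau<\tau/8$. So there are at least $J\tau k/300>3k\ge2K$ good roots.

Next we find a solution of $u=v$ near each good root $\omega$. For $|x-\frac12|\le\frac14$ put $\zeta(x)=\omega x^{1/M}$, using the principal branch. Then $\zeta(x)^M=x$, $|\zeta(x)-\omega|\le2/M$ and $|\zeta(x)^k-\omega^k|\le2/J$. By \eqref{eq:beta},
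\[
|g(\zeta(x))-g(\omega)|\le o(1)+32\eta/J\le\eta\tau .
\]
Hence $|g(\zeta(x))e^{\ii\tau/2}/v-1|\le\tau/7$. Taking a logarithm, we can write
\[
u(\zeta(x))=v\exp\big(\ii\tau(x-\tfrac12+\phi(x))\big),
\]
with $\phi$ holomorphic and $|\phi|\le1/6$. By Rouch\'e's theorem the exponent has a zero in the disc. We obtain a point $\zeta_\omega$ with
\[
u(\zeta_\omega)=v,\qquad\tfrac14\le|\zeta_\omega|^M\le\tfrac34,\qquad|\arg(\zeta_\omega/\omega)|\le\frac\pi{6M}.
\]
The function $\zeta^{d\ell}G_F$ is holomorphic on the closed disc, and $1-|\zeta_\omega|^2\ge1/(4M)$. The standard bound for point evaluation in the Hardy space gives
\begin{equation}\label{eq:nodes}
|F(\zeta_\omega,v)|=|G_F(\zeta_\omega)|\le4^{dJ}\cdot2\sqrt M\,\|G_F\|_2 .
\end{equation}

Finally, interpolate $F(\cdot,v)$ at $2K-1$ of these points. If $\omega,\omega'$ are $l$ steps apart in the cycle of $M$th roots of unity, then the angle between $\zeta_\omega$ and $\zeta_{\omega'}$ is at least $\pi l/M$. Both points have modulus at least $1/2$, so $|\zeta_\omega-\zeta_{\omega'}|\ge l/M$. For a given $\omega$, each value of $l$ occurs at most twice. Every Lagrange basis polynomial is therefore bounded on $\T$ by
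\[
\frac{(2M)^{2K-2}}{((K-1)!)^2}\le\Big(\frac{2eM}{K-1}\Big)^{2K-2}\le(11J)^{3k}\le e^{M/2}.
\]
Together with \eqref{eq:nodes}, this gives $\|F\|\le\sup_{\T\times\T}|F|\le e^M\|G_F\|_2$.
\end{proof}

\subsection{Correction to an exact solution}

\begin{proof}[Proof of Proposition \ref{prop:dense}]
Let $\mathcal Y$ be the space of polynomials of degree less than $N+d\ell$, with the $L^2$ norm. For $y\in\mathcal Y$ define a linear functional $\Lambda(y)\in\cF^*$ by
\[
\Lambda(y)F=\int\zeta^{1-N}Q^{-2}\,F\big(\zeta,ue^{Q^2y}\big)\,d\nu .
\]
Thus $\Lambda(y)=0$ means that $ue^{Q^2y}$ satisfies \eqref{eq:moments}. Expanding the exponential, write
\[
\Lambda(y)=\Lambda(0)+\Lambda_1y+R(y),\qquad
(\Lambda_1y)F=\int\zeta^{1-N}y\,G_{v\partial_vF}\,d\nu .
\]
By \eqref{eq:small}, $\|\Lambda(0)\|\le e^{-15H}$. We have $\|Q^2y\|_\infty=O(\sqrt N)\|y\|_2$, and $|e^t-1-t|\le|t|^2$ for $|t|\le1$. So \eqref{eq:growth} gives $\|R(y)\|\le e^{5H}\|y\|_2^2$ whenever $\|y\|_2\le e^{-10H}$.

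The function $G=G_{v\partial_vF}$ has no Fourier modes below $-d\ell$, and $\|v\partial_vF\|\ge\|F\|$. By Lemma \ref{lem:norming} and the second bound in \eqref{eq:small},
\[
\sup_{\|y\|_2=1}|(\Lambda_1y)F|=\Big(\sum_{l<N}|\hat G(l)|^2\Big)^{1/2}
\ge(e^{-M}-e^{-15H})\|v\partial_vF\|\ge e^{-H}\|F\| .
\]
Hence $\Lambda_1:\mathcal Y\to\cF^*$ has a linear right inverse $\Lambda_1^\dagger$ of norm at most $e^H$. On the ball $\|y\|_2\le e^{-10H}$, the continuous map
\[
y\mapsto-\Lambda_1^\dagger\big(\Lambda(0)+R(y)\big)
\]
takes values of norm at most $2e^{-14H}$. By Brouwer's theorem it has a fixed point $y$, and then $\Lambda(y)=0$.

Define
\[
b=\frac{1-6\eta}{ue^{Q^2y}}=\frac{Z(\zeta^k)}{u_0(\zeta)}\,e^{-Q^2y}.
\]
The function $ue^{Q^2y}$ has the form required in Lemma \ref{lem:chains}, with the same $Q$ and $d$ as $u$. Therefore
\[
\dim\ker T_N(b)^\ell\ge(k-d)JM=(1-o(1))M^2=(5-o(1))c_0N\ge4c_0N ,
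\]
and $\ell=JM\le J\sqrt N$. Since $\|Q^2y\|_\infty\to0$, (U1) and \eqref{eq:Z} give $1-8\eta\le|b|\le1-\eta$ and $\|b-1/u_0\|_1<\vep/2$. With (U3), this proves the assertions about $|b|$ and $\hat b$. By \eqref{eq:avg}, $h_b(v)$ converges uniformly in $v$ to the double integral in (U4). So $b\in\cA$ for all large $N$.
\end{proof}

\appendix
\section{Some matrix inequalities}\label{app}

We use Weyl's inequalities (see \cite{Bhatia}):
\begin{equation}\label{eq:weyl}
\prod_{i\le j}|\lambda_i(A)|\le\prod_{i\le j}s_i(A)\ \text{ for every }j,\qquad\sum_i|\lambda_i(A)|\le\|A\|_\tr .
\end{equation}

\begin{lemma}
Let $A,A'$ be $n\times n$ matrices, let $0<\vep\le1$, and let $R\ge\max(1,\|A\|,\|A'\|)$. Then
\begin{align}
|\Phi_\vep(A)-\Phi_\vep(A')|&\le\vep^{-1}\|A-A'\|_\tr,\label{eq:lip}\\
|\Phi_\vep(A)-\Phi_\vep(A')|&\le\rank(A-A')\log(R/\vep).\label{eq:rank}
\end{align}
Moreover, for $f\in L^1$,
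\begin{equation}\label{eq:toeptr}
\|T_N(f)\|\le\|T_N(f)\|_\tr\le N\|f\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
The function $\log\max(\cdot,\vep)$ is $\vep^{-1}$-Lipschitz, and Mirsky's inequality \cite{Bhatia} states that $\sum_i|s_i(A)-s_i(A')|\le\|A-A'\|_\tr$. This gives \eqref{eq:lip}. For \eqref{eq:rank}, write
\[
\Phi_\vep(A)=n\log\vep+\int_\vep^R\#\{i:s_i(A)>t\}\,\frac{dt}t .
\]
By the min-max principle, the counting functions of $A$ and $A'$ differ by at most $\rank(A-A')$. Finally, $T_N(f)=\int f(\zeta)\,x_\zeta x_\zeta^*\,d\nu$ with $x_\zeta=(\zeta^{-i})_{0\le i<N}$, and $\|x_\zeta x_\zeta^*\|_\tr=N$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Basak} A. Basak, \emph{Spectral properties of random perturbations of non-normal Toeplitz matrices}, arXiv:2509.13274.

\bibitem{BPZ0} A. Basak, E. Paquette and O. Zeitouni, \emph{Regularization of non-normal matrices by Gaussian noise -- the banded Toeplitz and twisted Toeplitz cases}, Forum Math. Sigma 7 (2019), e3.

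\bibitem{BPZ} A. Basak, E. Paquette and O. Zeitouni, \emph{Spectrum of random perturbations of Toeplitz matrices with finite symbols}, Trans. Amer. Math. Soc. 373 (2020); arXiv:1812.06207.

\bibitem{Basor} E. Basor, \emph{A localization theorem for Toeplitz determinants}, Indiana Univ. Math. J. 28 (1979).

\bibitem{BKW} B. Beckermann, D. Kressner and H. Wilber, \emph{Compression properties for large Toeplitz-like matrices}, arXiv:2502.09823.

\bibitem{Bhatia} R. Bhatia, \emph{Matrix Analysis}, Springer, 1997.

\bibitem{BC} C. Bordenave and D. Chafa\"{\i}, \emph{Around the circular law}, Probab. Surv. 9 (2012), 1--89.

\bibitem{BS} A. B\"ottcher and B. Silbermann, \emph{Introduction to Large Truncated Toeplitz Matrices}, Springer, 1999.

\bibitem{BW} A. B\"ottcher and H. Widom, \emph{Szeg\"o via Jacobi}, Linear Algebra Appl. 419 (2006).

\bibitem{GWZ} A. Guionnet, P. M. Wood and O. Zeitouni, \emph{Convergence of the spectral measure of non-normal matrices}, Proc. Amer. Math. Soc. 142 (2014); arXiv:1110.2471.

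\bibitem{Libby} R. A. Libby, \emph{Spectral asymptotics for Toeplitz matrices having certain piecewise continuous symbols}, arXiv:1807.01441.

\bibitem{Noel} L. No\"el, \emph{Probabilistic Weyl law for twisted Toeplitz matrices with rough symbols}, arXiv:2604.07370.

\bibitem{OW} S. O'Rourke and P. M. Wood, \emph{Quantitative results for banded Toeplitz matrices subject to random and deterministic perturbations}, arXiv:2106.04785.

\bibitem{Rog} B. A. Rogozin, \emph{On the increase of dispersion of sums of independent random variables}, Theory Probab. Appl. 6 (1961).

\bibitem{SV} J. Sj\"ostrand and M. Vogel, \emph{General Toeplitz matrices subject to Gaussian perturbations}, Ann. Henri Poincar\'e 22 (2021); arXiv:1905.10265.

\bibitem{TV08} T. Tao and V. Vu, \emph{Random matrices: the circular law}, Commun. Contemp. Math. 10 (2008).

\bibitem{TV10} T. Tao and V. Vu, \emph{Random matrices: universality of ESDs and the circular law}, with an appendix by M. Krishnapur, Ann. Probab. 38 (2010).

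\bibitem{VZ} M. Vogel and O. Zeitouni, \emph{Deterministic equivalence for noisy perturbations}, arXiv:2001.09024.

\bibitem{Widom} H. Widom, \emph{Eigenvalue distribution of nonselfadjoint Toeplitz matrices and the asymptotics of Toeplitz determinants in the case of nonvanishing index}, Oper. Theory Adv. Appl. 48 (1990).

\end{thebibliography}

\end{document}
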